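\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,indentfirst}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem*{Remark}{Remark}
\def\RR{{\mathbb R}}
\def\NN{{\mathbb N}}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\Id{\operatorname{Id}}
\def\Sing{\operatorname{Sing}}
\def\eps{\varepsilon}

\begin{document}

\title{Chain recurrent classes with singularities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for a dense open set of three-dimensional $C^1$ vector fields, every non-trivial chain recurrent class with a singularity is a singular hyperbolic attractor or repeller. No domination is assumed. We also prove that, generically, the basins of the hyperbolic and singular hyperbolic attractors are dense.
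\end{abstract}

\section{Introduction}

The Lorenz attractor shows that recurrent orbits of a flow can accumulate on a singularity in a robust way. Morales, Pacifico and Pujals \cite{MPP04} described its structure by the notion of \emph{singular hyperbolicity}. In dimension three, no other robust behavior is expected to occur around a singularity. This is part of the following conjecture (see \cite{BGY15,CrY17}).

\begin{Conjecture}\label{Con:smale}
For a $C^1$ generic three-dimensional vector field, every chain recurrent class is hyperbolic or singular hyperbolic.
\end{Conjecture}

A more modest question, posed in every dimension, is due to Bonatti \cite{Bon11}.

\begin{Conjecture}\label{Con:periodic}
For a $C^1$ generic vector field, a non-trivial chain recurrent class with a singularity contains a periodic orbit.
\end{Conjecture}

Let us fix the terminology. Throughout, $M$ is a closed Riemannian manifold of dimension three and ${\cal X}^1(M)$ is the space of $C^1$ vector fields. The flow of $X$ is $\phi_t$ and its tangent flow is $\Phi_t$. We write $x\dashv y$, and say that $y$ is \emph{attainable} from $x$, if for each $\eps>0$ there are points $x_0=x,\dots,x_n=y$ and times $t_i\ge1$, with $n\geq 1$ and $d(\phi_{t_i}(x_i),x_{i+1})<\eps$. The \emph{chain recurrent class} $C(x)$ of a point with $x\dashv x$ is the set of $y$ such that $x\dashv y\dashv x$. It is \emph{trivial} if it is a singularity or a periodic orbit. The \emph{index} of a hyperbolic singularity is its stable dimension.

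A compact invariant set is \emph{singular hyperbolic} if, for $X$ or for $-X$, it has a dominated splitting $E^s\oplus F$ for $\Phi_t$ such that $E^s$ is a uniformly contracted line bundle and the area on $F$ is uniformly expanded. An \emph{attractor} is a transitive set which is the maximal invariant set of a trapping neighborhood.

For generic $X$, a non-trivial class $C(\sigma)$ of a singularity was known to be singular hyperbolic under each of the following hypotheses.
\begin{itemize}
\item The tangent flow on $C(\sigma)$ has a dominated splitting, and $C(\sigma)$ contains a periodic orbit (Bonatti, Gan and Yang \cite{BGY15}).
\item The tangent flow on $C(\sigma)$ has a dominated splitting (Gan and Yang \cite{GaY18}).
\item The linear Poincar\'e flow on $C(\sigma)$ has a dominated splitting; this holds away from homoclinic tangencies (Crovisier and Yang \cite{CrY17}).
\end{itemize}
The case without domination is left open in \cite{CrY17}, where ruling out singularities with a complex eigenvalue is singled out as an important case. Our main result removes all these hypotheses.

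\begin{theoremalph}\label{Thm:A}
Assume that $\dim M=3$. There is a dense open set ${\cal U}\subset{\cal X}^1(M)$ such that for $X\in\cal U$, every non-trivial chain recurrent class containing a singularity is singular hyperbolic. It is an attractor or a repeller, and it is a homoclinic class.
\end{theoremalph}

In particular Conjecture~\ref{Con:periodic} holds in dimension three. Moreover, for $X\in\cal U$, a singularity with a complex eigenvalue is its own chain recurrent class, and singularities of different indices lie in different classes.

The proof follows one orbit, namely a separatrix of the singularity. It applies equally to the orbit of a given point, and this gives a second result.

\begin{theoremalph}\label{Thm:B}
Assume that $\dim M=3$. For $C^1$ generic $X$, the union of the basins of the hyperbolic attractors (sinks included) and of the singular hyperbolic attractors is open and dense in $M$.
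\end{theoremalph}

\begin{corollaryalph}\label{Cor:C}
For a $C^1$ generic diffeomorphism of a closed surface, the union of the basins of the hyperbolic attractors (sinks included) is open and dense.
\end{corollaryalph}

These conclusions were known for systems with finitely many sinks \cite{Ara87,MoP03,ARS13}. They answer, for these two classes of systems, the question whether the basins of essential attractors are dense (see \cite[Section 2.3]{Cro14}). In higher dimension generic systems may have no attractor at all \cite{BLY13}.

\begin{Remark}
We do not prove Conjecture~\ref{Con:smale}. Theorem~\ref{Thm:A} reduces it to classes without singularities. That case contains Smale's conjecture on the $C^1$ density of hyperbolicity for surface diffeomorphisms.
\end{Remark}

We describe the proof and its sources. If $C(\sigma)$ is non-trivial and $\sigma$ has index $2$, no small perturbation sends $W^u(\sigma)$ into the basin of a sink; this robustness was exploited in \cite{GaY18}. We replace $X$ by a smooth approximation and study its invariant measures, as Gan, Yang and Zheng \cite{GYZ22} do away from tangencies. By a volume argument, some ergodic measure attainable from $\sigma$ has non-positive mean divergence. There are three cases.
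\begin{itemize}
\item Its largest Lyapunov exponent is zero. We create a sink whose basin meets $W^u(\sigma)$ (Section~\ref{Sec:zero}). This is the main new step. Ma\~n\'e's ergodic closing lemma \cite{Man82} creates a sink, but it does not say which orbits are attracted.
\item It is hyperbolic and not a singularity. Katok's closing lemma gives almost dissipative saddles. They are uniformly dominated, by an argument that Potrie \cite{Pot10} used for Lyapunov stable homoclinic classes and that relies on Gourmelon's version of Franks' lemma \cite{Gou16} (Section~\ref{Sec:periodic}).
\item It is a singularity. We then study its homoclinic loops (Section~\ref{Sec:sing}).
\end{itemize}
The outcome is that the linear Poincar\'e flow on $C(\sigma)$ is dominated, and we conclude by \cite{CrY17,GaY18}.

\section{Preliminaries}

\subsection{Dominated splittings}

Let ${\cal N}$ be the normal bundle of $X$ over $M\setminus\Sing(X)$. The \emph{linear Poincar\'e flow} $\psi_t$ is the orthogonal projection of $\Phi_t$ on $\cal N$. For $|t|\le1$ it is bounded, uniformly for vector fields near $X$. An invariant set is \emph{$T$-dominated} if over its regular points there are invariant line bundles $E,F\subset\cal N$ with
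$$\|\psi_T|_{E(x)}\|\le\tfrac12\|\psi_T|_{F(x)}\|.$$
It is \emph{dominated} if this holds for some $T$. If $Y_k\to X$, a Hausdorff limit of $T$-dominated sets of $Y_k$ is $T$-dominated for $X$.

For a periodic orbit $\gamma$ of period $\pi$, let $\dv(\gamma)$ be the average of $\dv X$ over $\gamma$. Then $|\det\psi_\pi|=e^{\pi\dv(\gamma)}$.

The next lemma goes back to Ma\~n\'e \cite{Man82}; see also \cite{BoV05}.

\begin{Lemma}\label{Lem:exchange}
Given $K,\eps>0$, there is $T\in\NN$ with the following property. Let $A_0,\dots,A_{T-1}$ be isomorphisms between Euclidean planes, with $\|A_i^{\pm1}\|\le K$ and product $A$. Let $E,F$ be lines with $\|A|_E\|\ge\frac12\|A|_F\|$. Then there are $b_i$ with $\|b_i\|\le\eps$ such that the product of the maps $A_i(\Id+b_i)$ sends $F$ to $A(E)$.
\end{Lemma}

\begin{proof}
Fix a small angle $\alpha$. If the images of $E$ and $F$ make an angle less than $\alpha$ at some time, one rotation suffices. Otherwise, tilt $F$ slightly towards $E$ at time $0$. At each step contract the image of $F$ by a factor $1-\eps'$, with $\eps'=\eps'(\alpha,\eps)$, and fix the image of $E$. If $T$ is large, the tilted line ends within angle $\alpha$ of $A(E)$. Finish with a rotation.
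\end{proof}

\subsection{Chain recurrence}

The relation $\dashv$ is transitive, and it is closed in $(X,x,y)$. A \emph{quasi-attractor} is a chain recurrent class which contains every point attainable from it. We use the connecting lemma for pseudo-orbits of Bonatti and Crovisier \cite{BoC04}; see \cite{GaY18,SGW14} for its statement for flows.

\begin{Lemma}\label{Lem:BC}
If the singularities and periodic orbits of $Y$ are hyperbolic and $x\dashv y$, then $y$ is on the forward orbit of $x$ for vector fields arbitrarily $C^1$ close to $Y$.
\end{Lemma}

To prove both theorems at once, we call \emph{starting set} $S$ either a point $z\in M$ or the unstable manifold of a hyperbolic singularity $\sigma$ of index $2$. For a nearby field $Z$ we put $S_Z=\{z\}$ or $S_Z=W^u(\sigma_Z)$ respectively. We let $A(Z)$ be the set of points attainable from $z$ or from $\sigma_Z$. It is compact and upper semi-continuous in $Z$.

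We say that $S$ \emph{reaches} a set for $Z$ if the forward orbit of some point of $S_Z$ meets that set. We say that $S$ is \emph{free} at $X$ if, for every $Z$ near $X$, $S$ does not reach the basin of a periodic sink. This is an open condition on $X$.

\begin{Lemma}\label{Lem:volume}
The set $A(Y)$ supports an ergodic measure $\nu$ with $\int\dv Y\,d\nu\le0$.
\end{Lemma}

\begin{proof}
Let $U$ be the open set of points attainable by $\eps$-chains. It satisfies $\phi_t(U)\subset U$ for $t\ge1$. By Jensen's inequality, the average over $U$ of $\int_0^t\dv Y\circ\phi_s\,ds$ is at most $\log({\rm vol}\,M/{\rm vol}\,U)$. Letting $t\to\infty$ gives an invariant measure on $\overline U$ with non-positive mean divergence. Let $\eps\to0$ and take an ergodic component.
\end{proof}

\subsection{Generic results}

Fix a countable dense set ${\cal D}\subset M$.

\begin{Lemma}\label{Lem:generic}
There is a dense $G_\delta$ set ${\cal G}\subset{\cal X}^1(M)$ whose elements $X$ have the following properties.
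\begin{enumerate}
\item $X$ is Kupka-Smale. At each singularity the eigenvalues are simple, the divergence is non-zero, and no two eigenvalues have opposite real parts.
\item If $\sigma$ has index $2$ and $C(\sigma)$ is non-trivial, then $C(\sigma)$ is a quasi-attractor and each separatrix of $W^u(\sigma)$ is dense in it. Moreover $W^u(\sigma_Z)\subset C(\sigma_Z)$ for all $Z$ near $X$. The same holds for $-X$.
\item If two singularities lie in the same class, so do their continuations for all $Z$ near $X$.
\item A class which contains a periodic orbit is its homoclinic class.
\item A dominated chain transitive set without singularities is hyperbolic.
\item A dominated non-trivial class with a singularity is a singular hyperbolic attractor or repeller.
\item For $z\in\cal D$, every point attainable from $z$ lies in the closure of the forward orbit of $z$. Either $z$ is in the basin of a periodic sink, or $\{z\}$ is free at $X$.
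\end{enumerate}
\end{Lemma}

\begin{Remark}
For Items 2 and 4 see \cite[Section 2]{BGY15} and \cite[Proposition 2.1]{CrY21}. Item 5 is \cite[Lemma 3.1]{BGY15}. Item 6 combines \cite[Theorem A]{CrY17} with \cite[Theorem C]{GaY18}. Item 3 holds because the condition is closed in $Z$, and the boundary of a closed set is nowhere dense. The first part of Item 7 follows from Lemma~\ref{Lem:BC} at the continuity points of the lower semi-continuous map which sends $X$ to the closure of the forward orbit of $z$. The second part holds on a dense open set.
\end{Remark}

We will work in the following situation:
\begin{itemize}
\item[$(\star)$] $X\in\cal G$, the starting set $S$ is free at $X$, and $\Lambda\subset A(X)$ is a quasi-attractor which contains every compact invariant subset of $A(X)$.
\end{itemize}
By Item 2 this holds for $S=W^u(\sigma)$ and $\Lambda=C(\sigma)$, when $\sigma$ has index $2$ and $C(\sigma)$ is non-trivial. By Item 7 it holds for $S=\{z\}$ and $\Lambda=\omega(z)$, when $z\in\cal D$ is not in the basin of a periodic sink.

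\begin{Lemma}\label{Lem:limit}
Assume $(\star)$. Let $Y_k\to X$, and let $\gamma_k\subset A(Y_k)$ be periodic orbits converging to $\Gamma$. Then $\Gamma$ is a chain transitive subset of $\Lambda$. If it contains a singularity, then $\Gamma=\Lambda$.
\end{Lemma}

\begin{proof}
The first claim follows from the semi-continuity of $A$. A singularity in $\Gamma$ is a saddle, and $\Gamma$ contains a separatrix of its one-dimensional invariant manifold. This separatrix is dense in $\Lambda$ by Item 2.
\end{proof}

\subsection{Elementary perturbations}

We use three standard perturbations. Transverse discs are identified with discs of $\RR^2$.

\medskip
\noindent{\bf (P1) Pushing an orbit} (the lift axiom of \cite{PuR83}). Let $p$ be a regular point of $Y$ and $\eps>0$. There are a transverse disc at $p$, small numbers $\tau,\eps'>0$ and a neighborhood of $Y$ with the following property. For $Z$ in this neighborhood, a ball $B(u,r)$ of the disc and $|u'-u|\le\eps'r$, there is an $\eps$-perturbation of $Z$, supported in $\phi^Z_{(0,\tau)}(B(u,r))$, for which the orbit of $u$ leaves this tube along the $Z$-orbit of $u'$.

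Pushes in disjoint tubes can be made simultaneously. One consequence is that an orbit from $S$ to the stable manifold of a periodic orbit, or a homoclinic orbit of a singularity, can be restored by a small push after a small change of the field. So we can make the field smooth, and linear near a singularity, while keeping such an orbit.

\medskip
\noindent{\bf (P2) Changing a holonomy.} Let $\Sigma\times[-1,0]$ be a flow box of a smooth field $Y$. Let $h$ be a compactly supported diffeomorphism of $\Sigma$ which is $C^1$ close to the identity. The linear isotopy from $\Id$ to $h$ gives a field $Y'$ whose holonomy through the box is $h$. It equals $Y$ outside $\supp(h)\times[-1,0]$, and $\|Y'-Y\|_{C^1}\le C\|h-\Id\|_{C^1}$, where $C$ depends only on the box.

\medskip
\noindent{\bf (P3) Franks' lemma.} Let $Z$ be smooth and close to $X$, and let $b$ be a small endomorphism of ${\cal N}_p$. Put $B(t)=\chi'(t)\,\psi_t\log(\Id+b)\,\psi_t^{-1}$, where $\chi$ goes from $0$ to $1$ on $[0,1]$ and is constant near the endpoints. In tubular coordinates $(t,v)$ around $\phi_{[0,1]}(p)$, add to $Z$ the field $B(t)v$, cut off at a small radius. The orbit is kept and $\psi_1$ becomes $\psi_1(\Id+b)$. When the radius is small enough, the $C^1$ size is at most $C\|b\|$, where $C$ depends only on $X$.

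\section{A connecting lemma with prescribed jumps}

We need a connecting lemma whose perturbation avoids a given closed set. It is a variant of the perturbation boxes of \cite{BoC04}, and its proof uses the shortcuts of Hayashi \cite{Hay97} as organized in \cite{Arn01,BoC04}. We begin with a planar form of Pugh's algebraic lemma \cite{PuR83}.

\begin{Lemma}\label{Lem:pugh}
Let $|\cdot|_t$, $t\ge1$, be Euclidean norms on $\RR^2$, and let $\theta,\eta>0$. There are a Euclidean norm $N$ and linear maps $L_0=\Id,L_1,\dots,L_H=0$ such that for all $v$,
$$N(L_tv)\le(1+\eta)N(v),\qquad |L_tv-L_{t-1}v|_t\le\theta\,r_tN(v),$$
where $r_t=\min\{|v|_t:N(v)=1\}$.
\end{Lemma}

\begin{proof}
Let $E_t=\{|v|_t\le r_t\}$. It is the largest $|\cdot|_t$-ball inside the unit ball of $N$. If infinitely many of the norms have bounded eccentricity, take the standard norm for $N$, and move $v$ to $0$ along a segment by small steps at those times.

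Otherwise, along a subsequence, the eccentricities tend to infinity and the long axes converge, say to the horizontal axis. Fix $k>2/\theta$. Put $N(x,y)^2=(x/L)^2+y^2$ and use the coordinates $(x/L,y)$. For the first $k$ times, $E_t$ tends to the vertical diameter of the unit disc as $L\to\infty$. Fix a large $L$. Then $E_t$ tends to the horizontal diameter as $t\to\infty$ along the subsequence.

So there are $2k$ increasing times at which the sets $E_t$ contain vectors $u_1,\dots,u_k$ close to $(0,1)$, and then $w_1,\dots,w_k$ close to $(1,0)$. Write $v=\frac ak\sum u_i+\frac bk\sum w_i$, with $|a|,|b|\le2N(v)$, and subtract these $2k$ terms one at a time. The resulting path is close to a vertical segment followed by a horizontal one, along which $N$ does not increase.
\end{proof}

Let $\Omega$ be an open subset of a transverse disc. A \emph{broken orbit} is a finite sequence of orbit segments such that the end $u$ of each one and the beginning $u'$ of the next lie in $\Omega$. It is \emph{$\theta_0$-admissible} if $|u-u'|\le\theta_0\dist(u,\partial\Omega)$ at each jump.

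\begin{Proposition}\label{Pro:box}
Let $x$ be a regular non-periodic point of $Y$ such that $\omega(x)$ contains a regular point, and let $\eps>0$. There are a transverse disc $\Sigma_0$ at $x$, numbers $T_0,\theta_0>0$ and a neighborhood $\cal V$ of $Y$ with the following property.

Let $Z\in\cal V$ and let $\Omega\subset\Sigma_0$ be open. Then ${\cal T}=\phi^Z_{[0,T_0]}(\Omega)$ is an embedded flow box. If a $\theta_0$-admissible broken orbit of $Z$ goes from $p\notin\cal T$ to $q\notin\cal T$, then $q$ is on the forward orbit of $p$ for an $\eps$-perturbation of $Z$ supported in a compact subset of $\cal T$.
\end{Proposition}

\begin{proof}
Apply (P1) at a regular point of $\omega(x)$. The orbit of $x$ crosses the corresponding disc, near its center, at times $0<t_1<t_2<\cdots$. On a transversal at $x$, let $|v|_j$ be the length of the image of $v$ under the derivative of the holonomy up to time $t_j$. Put $\kappa=64/\eps'$ and $\theta=\kappa^{-K-1}/4$, where $K$ is a universal constant given below. Lemma~\ref{Lem:pugh}, with $\eta=1$, gives $N,H,L_j,r_j$.

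Let $T_0=t_H+1$. Take $\Sigma_0$ and $\cal V$ so small that the flow box is embedded and the $j$-th holonomy, $j\le H$, is $2$-bi-Lipschitz from $|\cdot|_j$ to the Euclidean norm. The \emph{core} of a $|\cdot|_j$-ball of radius $r$ is the concentric ball of radius $4r/\kappa$. If $u,u'$ lie in the core of such a ball in $\Omega$, then a push at time $t_j$, supported over the ball, sends the orbit of $u$ to the orbit of $u'$.

Let $d(u)$ be the $N$-distance from $u$ to $\partial\Omega$. Choose $\theta_0$ so that admissible jumps satisfy $N(u-u')\le d(u)/100$. List all the passages $(u_i,u_i')$ of the broken orbit through $\Omega$, with $u_i'=u_i$ when there is no jump.

\smallskip
\emph{First shortcuts.} Let $i$ be the last index with $N(u_i-u_1)\le d(u_1)/100$. Jump directly from $u_1$ to $u'_i$, and repeat from $u_{i+1}$. We obtain a broken orbit from $p$ to $q$ with passages $(p_a,q_a)$. With $d_a=d(p_a)$, they satisfy
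$$N(q_a-p_a)\le d_a/40,\qquad N(p_b-p_a)>d_a/100\quad(b>a).$$
Let $U_a$ be the $N$-ball of center $p_a$ and radius $d_a/2$. If $U_a$ meets $U_b$, then $d_a/3\le d_b\le3d_a$. Hence each $U_a$ meets at most $K$ of these balls, itself included, for a universal $K$.

Put $p_a^j=q_a+L_j(p_a-q_a)$. These points go from $p_a^0=p_a$ to $p_a^H=q_a$ and stay within $N$-distance $d_a/10$ of $p_a$. Moreover $|p_a^j-p_a^{j-1}|_j\le\theta r_jd_a$.

\smallskip
\emph{Disjoint balls.} Fix $j$. Attach to each $a$ the $|\cdot|_j$-ball of center $p_a^j$ and radius $\kappa\theta r_jd_a$. If two balls meet, dilate the larger one by $\kappa$, discard the other, and attach the indices of both to the new ball. Its core contains the two old balls.

At any stage a ball has a center $p_a^j$ and a radius $\kappa^i\theta r_jd_a$, where $i$ is at most the number of its indices. If $i\le K+1$, the ball lies in $U_a$. It then meets $U_b$ for each of its indices $b$, so it has at most $K$ indices. By induction $i\le K$ at all stages. We end with disjoint balls in $\Omega$, and each pair $p_a^{j-1},p_a^j$ lies in the core of the ball attached to $a$.

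\smallskip
\emph{Second shortcuts.} Order the steps $(a,j)$ lexicographically, and start at the first one. At step $(a,j)$, let $b$ be the last index attached to the same ball of level $j$ as $a$. Push from $p_a^{j-1}$ to $p_b^j$ in this ball, and continue with the step which follows $(b,j)$. Each ball is used at most once, and the supports of the pushes are disjoint. So these pushes produce a true orbit from $p$ to $q$.
\end{proof}

\begin{Lemma}\label{Lem:connect}
Let $Y$ be Kupka-Smale.
\begin{enumerate}
\item If an open set $O$ meets $A(Y)$, then $S$ reaches $O$ for fields arbitrarily close to $Y$.
\item If $\gamma\subset A(Y)$ is a periodic saddle, then $S$ reaches $W^s(\gamma_Z)$ for fields $Z$ arbitrarily close to $Y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $S$ is a point, Item 1 is Lemma~\ref{Lem:BC}. Let $S=W^u(\sigma)$, and assume that $S$ does not reach $O$ for $Y$. A point $y\in O\cap A(Y)$ is attainable from some $z\in W^u(\sigma)\setminus\{\sigma\}$. The set $\omega(z)$ is not a singularity: by transversality it would be a sink, equal to $y$. Apply Proposition~\ref{Pro:box} at $z$, with $\Omega$ a small disc around $z$. By Lemma~\ref{Lem:BC}, the orbit of $z$ passes through $y$ for some $Z$ arbitrarily close to $Y$. The local unstable manifold of $\sigma_Z$ crosses $\Omega$ close to $z$. One admissible jump joins it to $z$, and Item 1 follows.

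For Item 2, assume that $S$ does not already reach $W^s(\gamma)$. There is $w\in A(Y)\cap W^s_{loc}(\gamma)\setminus\gamma$. Apply Proposition~\ref{Pro:box} at $w$, with $\Omega$ a small disc around $w$. By Item 1, for some $Z$ arbitrarily close to $Y$, $S$ reaches a point of $\Omega$ arbitrarily close to $w$. One admissible jump joins this point to $W^s_{loc}(\gamma_Z)$.
\end{proof}

\section{Measures whose largest exponent vanishes}\label{Sec:zero}

An ergodic measure is \emph{aperiodic} if it is not carried by a singularity or a periodic orbit. Its support may contain singularities. Its \emph{exponents} $\lambda_1\le\lambda_2$ are those of $\psi_t$, and their sum is the mean divergence. This section proves the following.

\begin{Proposition}\label{Pro:capture}
Let $Y$ be a $C^\infty$ Kupka-Smale vector field. If $A(Y)$ supports an aperiodic ergodic measure with $\lambda_2=0$, then $S$ is not free at $Y$.
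\end{Proposition}

We will close a typical orbit by pushes whose supports are much smaller than the distance to the rest of the new periodic orbit. These pushes may deviate the orbit coming from $S$. But once that orbit enters one of the supports, admissible jumps can bring it to the periodic orbit.

\subsection{The return map}\label{Sub:return}

Fix $\eps>0$ and a typical point $x$ of the measure. If $S$ is a point, take $x$ outside its orbit. Proposition~\ref{Pro:box} gives $\Sigma_0,T_0,\theta_0$ and $\cal V$, which we take inside the $\eps$-ball around $Y$. Let $\Sigma\Subset\Sigma_0$ be a round disc centered at $x$. Take it so small that $\Sigma\times[-1,0]=\phi_{[-1,0]}(\Sigma)$ is a flow box, and that $\phi_{[-1,T_0]}(\overline\Sigma)$ does not contain $z$ (when $S=\{z\}$).

Let $P$ be the first return map to $\Sigma$, $\tau$ the return time, and $\nu$ the induced ergodic probability. The exponents of $P$ are $\lambda_i\int\tau\,d\nu$. We write $y_i=P^i(y)$.

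By Fubini's theorem, we can choose the radius of $\Sigma$ so that $\log\dist(\cdot,\partial\Sigma)$ is integrable for the measure induced on $\Sigma_0$. The first two derivatives of $\phi_t$ grow at most exponentially, and $\tau$ is integrable. Hence there is a function $r$, with $\log r\in L^1(\nu)$, such that $P$ is smooth on $B(y,r(y))\subset\Sigma$ and $\|DP^{\pm1}\|,\|D^2P\|\le1/r(y)$ there. So Pesin theory applies to $P$. Up to this point we have not used that $\lambda_2=0$.

Fix $c>0$ small compared with $\theta_0$, with the size of $\cal V$, and with the first exponent of $P$ if it is non-zero. Put $\delta=c/300$, and define
$$\|v\|_y=\sup_{k\ge0}e^{-\delta k}|DP^k(y)v|.$$
By the usual tempering argument, there is a measurable function $\ell\ge1$ such that almost everywhere:
\begin{itemize}
\item $e^{-\delta}\le\ell(y_1)/\ell(y)\le e^\delta$ and $|v|\le\|v\|_y\le\ell(y)|v|$;
\item on $B(y,1/\ell(y))\subset\Sigma$, the map $P$ is smooth and $e^{2\delta}$-Lipschitz from $\|\cdot\|_y$ to $\|\cdot\|_{y_1}$.
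\end{itemize}
We write $\ell_i=\ell(y_i)$.

\subsection{Three lemmas on returns}

The first lemma says that the distance of closest return decreases slowly along most orbits. Let
$$d_n(y)=\min\big\{1/\ell(y),\ \|y_j-y\|_y\ \ (1\le j\le n)\big\}.$$

\begin{Lemma}\label{Lem:tempered}
For each $n$, the set $G_n$ of points such that $d_n(y_i)\ge e^{-200\delta i}d_n(y)$ for all $i\ge0$ has measure at least $0.99$.
\end{Lemma}

\begin{proof}
The properties of $\ell$ give $d_n(y_1)\le e^{2\delta}d_n(y)$. So $g=2\delta+\log d_n-\log d_n\circ P$ is non-negative. By recurrence, its Birkhoff averages tend to $2\delta$ along a subsequence, so $\int g\,d\nu=2\delta$. By the maximal inequality, all its Birkhoff averages are at most $200\delta$ outside a set of measure $0.01$.
\end{proof}

The second lemma provides empty annuli. It fixes a universal constant $\eta$.

\begin{Lemma}\label{Lem:gap}
There is $\eta\in(0,1/10)$ with the following property. Let $N$ be a Euclidean norm and let $E'\subset E\subset\RR^2$ be finite sets. Let $s:E'\to(0,\infty)$ satisfy $N(y-y')\ge\min(s(y),s(y'))$ for $y\ne y'$. Then, with at most $\#E/100$ exceptions, each $y\in E'$ has a radius $R\in[s(y),2s(y)]$ such that no point of $E$ is at $N$-distance in $(R,(1+3\eta)R]$ from $y$.
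\end{Lemma}

\begin{proof}
Let $\eta=2^{-p}$. Choose maximal $2^{-k}$-separated sets $E_k\subset E$, with $E_k\subset E_{k+1}$. Let $y$ be an exception, with $2^{-k}\le s=s(y)<2^{-k+1}$. The radii $R=s(1+12\eta i)$ give at least $2^p/12$ points of $E$ within $3s$ of $y$, at mutual distances at least $6\eta s$. So at least $2^p/12$ points of $E_{k+p}$ lie within $4s$ of $y$. At most $C$ of them belong to $E_k$, for a universal $C$.

Conversely, a point of $E$ lies in $E_{k+p}\setminus E_k$ for at most $p$ values of $k$. For each such $k$ it is counted by at most $C$ exceptions, because these are $2^{-k}$-separated. So there are at most $Cp\,\#E/(2^p/12-C)$ exceptions. Take $p$ large.
\end{proof}

The third lemma is the linear part of the closing argument.

\begin{Lemma}\label{Lem:linear}
There are integers $1\le T\le H$ and disjoint compact sets $K_1,\dots,K_q\subset\supp\nu$ of typical points, of total measure at least $0.9$, on which $\ell$ is bounded, with the following property. To each $K_\alpha$ are associated a Euclidean norm $N$, linear maps $L_0=\Id,\dots,L_H=0$ and numbers $b_1,\dots,b_H>0$. For $y\in K_\alpha$, put $A_t=DP^t(y)$ and $r_t=\min\{|A_tv|:N(v)=1\}$. Then:
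\begin{enumerate}
\item[(a)] $N(L_tv)\le(1+\eta)N(v)$;
\item[(b)] $|A_t(L_t-L_{t-1})v|\le\delta\,b_tN(v)/(6\ell_t^2)$;
\item[(c)] for $t<H$, $b_{t+1}\ge e^{-c}b_t$ and $b_t\le\eta r_t/10$;
\item[(d)] $b_H\le e^{-c(H-T)}r_T/(40\ell_T)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
It is enough to find such data, with strict inequalities, for each $y$ in a set of measure greater than $0.95$. The data can then be chosen in a countable set, and the regularity of $\nu$ gives the sets $K_\alpha$.

\smallskip
\emph{Case $\lambda_1=0$.} The function
$$\beta(y)=\inf_{j\ge0}\frac{e^{cj/2}}{\ell_j\,\|DP^j(y)^{-1}\|}$$
is positive almost everywhere. For any norm $N$, the numbers
$$b_t=\frac\eta{50}\inf_{k\ge t}e^{c(k-t)/2}\,r_k/\ell_k$$
satisfy (c), and (d) whenever $T=H$. They also satisfy $b_t\ge\eta\beta(y_t)r_t/50$. By recurrence, $\beta(y_t)/\ell_t^2$ is bounded away from zero for infinitely many $t$. Apply Lemma~\ref{Lem:pugh} to the norms $|A_t\cdot|$ at these times, with $\theta$ small, and make no move at the other times. This gives (a) and (b) with some $H(y)$. We may increase $H(y)$ by setting $L_t=0$, so one value $T=H$ works for most $y$.

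\smallskip
\emph{Case $\lambda_1<0$.} We first index time from a typical point $w$, which will be $y_T$. Let $E^s\oplus E^c$ be the Oseledets splitting and $\angle$ its angle. Let $N^w$ be the norm for which unit vectors of $E^s(w)$ and $E^c(w)$ are orthonormal. For $k\in\mathbb Z$ put
$$p_k=\|DP^k|_{E^c(w)}\|,\qquad q_k=\|DP^k|_{E^s(w)}\|,\qquad r_k=\min_{N^w(v)=1}|DP^k(w)v|.$$
Then $r_k\ge\frac12\sin\angle(w_k)\min(p_k,q_k)$.

Put $b_J=e^{-cJ}r_0/(50\ell(w))$. Since $c$ is small compared with the stable exponent, we can fix $J\ge1$ such that $q_J<\delta b_J/(6\ell(w_J)^2)$ on a set of $w$ of measure $0.99$. For $k<J$ let
$$b_k=\min\Big\{e^{c(J-k)/2}b_J,\ \ \frac\eta{20}\min_{k\le i<J}e^{c(i-k)/2}r_i\Big\}.$$
The ratio $q_i/p_i$ is bounded below for $i\le J$. Hence $b_k/p_k\ge C(w)\beta(w_k)$ for $k\le0$, where $C(w)>0$ and
$$\beta(w)=\inf_{j\ge0}e^{cj/2}\sin\angle(w_j)\,\|DP^j|_{E^c(w)}\|>0.$$
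By recurrence, $\sum_{k\le0}\delta b_k/(6p_k\ell(w_k)^2)=\infty$. Fix $T$ such that the sum over $-T<k\le0$ exceeds $1$ on a set of measure $0.99$.

Now let $y=w_{-T}$ and $H=T+J$, shift all indices by $T$, and let $N$ be the pull-back of $N^w$. At the times $1,\dots,T$, reduce the $E^c$ component of $v$ monotonically to zero. By the choice of $T$, the steps can be taken to satisfy (b). At time $H$ remove the $E^s$ component; this step satisfies (b) by the choice of $J$. Properties (a), (c) and (d) hold by construction.
\end{proof}

\subsection{Proof of Proposition~\ref{Pro:capture}}

\noindent\emph{Step 1: choice of a return.}
For $y\in K_\alpha$ let $s_n(y)=\min_{1\le j\le n}N(y_j-y)$, where $N$ is the norm of $K_\alpha$. By recurrence, $s_n\to0$ almost everywhere. Choose disjoint neighborhoods $U_\alpha$ of the sets $K_\alpha$.

Given an orbit segment $x_0,\dots,x_{2n}$, apply Lemma~\ref{Lem:gap} for each $\alpha$. Take for $E$ the points of the segment in $U_\alpha$. Take for $E'$ the points $x_i\in K_\alpha$ with $i<n$ and $s_n(x_i)$ so small that the $N$-ball of radius $3s_n(x_i)$ around $x_i$ lies in $U_\alpha$. There are at most $(2n+1)/100$ exceptions in total. Integrating over $x_0$, we see that the points $y$ with $s_n(y)$ small which have no empty annulus among $y_1,\dots,y_n$ form a set of measure at most $0.03$.

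So for every large $n$ there are $y$ in some $K_\alpha$ and $R\in[s_n(y),2s_n(y)]$ such that $y_T\in G_n$ and $N(y_j-y)\notin(R,(1+3\eta)R]$ for $1\le j\le n$. We can also require that $R\to0$ as $n\to\infty$. Let $m\in[1,n]$ be the first index with $N(y_m-y)\le R$. Then
\begin{equation}\label{e:empty}
N(y_j-y)>(1+3\eta)R\qquad(1\le j<m).
\end{equation}
The sets $K_\alpha$ are compact and contain no periodic point, so $m\to\infty$. From now on $n$ is large.

\medskip
\noindent\emph{Step 2: a well separated loop.}
Let $v=y_m-y$ and define
$$\begin{array}{lll}
c_t=P^t(y+L_tv),&\varrho_t=Rb_t&(1\le t\le H),\\[2pt]
c_i=y_i,&\varrho_i=\varrho_He^{-c(i-H)}&(H\le i\le m).
\end{array}$$
Indices are taken modulo $m$, so $c_0=y_m=y+v$. We claim that
\begin{equation}\label{e:sep}
|c_i-c_j|\ge10\max(\varrho_i,\varrho_j)\qquad(i\ne j).
\end{equation}
Note first that for $t\le H$, the map $P^t$ is injective and is a diffeomorphism on a neighborhood of $y$ of uniform size. At scale $R$ it is close to its linear part $A_t$.

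Let $H\le i<j\le m$. We have $d_n(y_T)\ge s_n(y)r_T/2\ge Rr_T/4$. Since $y_T\in G_n$, property (d) gives
$$|y_i-y_j|\ge d_n(y_i)/\ell_i\ge e^{-201\delta(i-T)}Rr_T/(4\ell_T)\ge10\varrho_i\ge10\varrho_j .$$

Let $1\le t<H\le i\le m$. By (\ref{e:empty}) and (a), $N(y_{i-t}-y-L_tv)\ge2\eta R$. Applying $P^t$ gives $|y_i-c_t|\ge\eta Rr_t\ge10\varrho_t$. There is $i_0>H$, independent of $n$, such that also $\eta Rr_t\ge10\varrho_i$ when $i>i_0$.

Finally, the mutual distances of $c_1,\dots,c_{i_0}$ are bounded below independently of $n$. This proves (\ref{e:sep}).

Let $B_i$ be the closed $\|\cdot\|_{y_i}$-ball of center $c_i$ and radius $\varrho_i$. We have $\max_i\varrho_i\ell_i\to0$ as $n\to\infty$, and $c_t\to y_t$ for $t\le H$. Hence $B_i\subset B(y_i,1/\ell_i)$ and $\dist(c_i,\partial\Sigma)\ge10\varrho_i$. On the doubled balls $2B_i$, which are disjoint, define
$$D(u)=\|u-c_i\|_{y_i}/\varrho_i .$$

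\medskip
\noindent\emph{Step 3: a sink.}
For $1\le t\le H$ let $u_t=c_t-P(c_{t-1})$. By (b), $|u_t|\le\delta\varrho_t/(3\ell_t^2)$. Let $\chi$ be a bump function supported in the unit disc, equal to $1$ on the disc of radius $1/2$, with $|D\chi|\le3$. Put
$$h(u)=u+\sum_{t=1}^H\chi\big(\ell_t(u-c_t)/\varrho_t\big)\,u_t .$$
This map is supported in $\bigcup B_i$, and $h(P(c_i))=c_{i+1}$ for all $i$. On $2B_t$, the norm of $Dh-\Id$ is at most $\delta$, both for $|\cdot|$ and for $\|\cdot\|_{y_t}$. Since $\varrho_{i+1}\ge e^{-c}\varrho_i$, we get
\begin{equation}\label{e:growth}
D(h(P(u)))\le e^{2c}D(u)\qquad(u\in B_i).
\end{equation}
From $i=m$ to $i=1$ the change of norm costs an extra factor $\ell_1$. It is absorbed because $\varrho_m/\varrho_1\to0$.

Let $h'$ be supported in $\bigcup B_i$ and move points radially towards the centers $c_i$. Choose it equal to the homothety of ratio $e^{-3c}$ near each $c_i$, with $\|h'-\Id\|_{C^1}=O(c)$. Then (\ref{e:growth}) also holds for $h'\circ h\circ P$, and $\{c_i\}$ is a sink of this map.

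Realize $h'\circ h$ by (P2). We obtain $Y'\in\cal V$ with a periodic sink $\gamma$ through the points $c_i$. The difference $Y'-Y$ is supported in ${\cal B}=(\bigcup B_i)\times[-1,0]$.

\medskip
\noindent\emph{Step 4: reaching the sink.}
Let $u\in B_i$. By (\ref{e:sep}), $c_i$ is the point of $(\gamma\cap\Sigma)\cup\partial\Sigma$ closest to $u$. Jump from $u$ to $c_i+(1-\theta_0/2)(u-c_i)$, and follow $Y'$ until the next return to $\Sigma$. This multiplies $D$ by at most $(1-\theta_0/2)e^{2c}<1$. So finitely many such jumps lead from any point of $\bigcup B_i$ into the basin of $\gamma$.

The interior of $\cal B$ meets $A(Y)$, because $c_H=y_H\in\supp\nu$. By Lemma~\ref{Lem:connect}, $S$ reaches $\cal B$ for some fields $Y_k\to Y$. Let $Z_k=Y_k+(Y'-Y)$. Orbits of $Z_k$ and $Y_k$ agree until they first meet $\cal B$, so $S$ reaches $\cal B$ for $Z_k$ as well. The corresponding orbits then cross $\Sigma$ at points which accumulate on a point of $\bigcup B_i$.

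By continuity, for some large $k$ there is a broken orbit of $Z_k\in\cal V$ from $S_{Z_k}$ to the basin of the continuation $\gamma_k$ of $\gamma$, whose jumps satisfy
$$|u-u'|<\theta_0\dist\big(u,(\gamma_k\cap\Sigma)\cup\partial\Sigma\big).$$
Let $V$ be a compact forward invariant neighborhood of $\gamma_k$ inside its basin. If $V$ is small, the jumps are $\theta_0$-admissible for $\Omega=\Sigma\setminus V$. Continue the broken orbit until it meets $V\cap\Sigma$, and apply Proposition~\ref{Pro:box}. Orbits starting in $V\cap\Sigma$ never enter the flow box over $\Omega$, so they are not modified. Hence, for a field $2\eps$-close to $Y$, $S$ reaches the basin of the sink $\gamma_k$. \qed

\section{Dissipative periodic orbits}\label{Sec:periodic}

The following proposition adapts to flows the argument of Potrie \cite{Pot10}. Its proof includes the case of Gourmelon's theorem \cite{Gou16} that we need.

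\begin{Proposition}\label{Pro:saddle}
If $S$ is free at $X$, there are a neighborhood ${\cal U}_0$ of $X$ and $\delta,T,\pi_0>0$ with the following property. Let $\gamma$ be a periodic saddle of $Z\in{\cal U}_0$, of period $\pi>\pi_0$, with $\dv(\gamma)<\delta$. Assume either that $S$ reaches $W^s(\gamma)$, or that $Z$ is Kupka-Smale and $\gamma\subset A(Z)$. Then $\gamma$ is $T$-dominated.
\end{Proposition}

\begin{proof}
Take ${\cal U}_0$ and $\eps$ so small that perturbations (P3) with $\|b\|\le3\eps$ stay well inside the neighborhood where $S$ is free. Put $\delta=\eps$, and let $T$ be given by Lemma~\ref{Lem:exchange}. Suppose that $\|\psi_T|_{E^s(p)}\|>\frac12\|\psi_T|_{E^u(p)}\|$ at some $p\in\gamma$. This condition is open. By Lemma~\ref{Lem:connect} and (P1), we may assume that $Z$ is smooth and that $S$ reaches $W^s(\gamma)$.

\smallskip
\emph{A path of linear maps.} Cut $\gamma$, starting at $p$, into $\lfloor\pi\rfloor$ unit intervals and a remainder. First deform each map $\psi_1$ by homotheties to $e^{-\delta}\psi_1$. Then, on the first $T$ intervals, deform it by the factors $\Id+tb_i$, $0\le t\le1$, given by Lemma~\ref{Lem:exchange}. This gives a smooth path $A_s$, $0\le s\le1$, of linear return maps at $p$, with the first part ending at $s=1/2$.

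We have $|\det A_{1/2}|\le e^{-\delta\pi/2}$, so the eigenvalue $\lambda$ of $A_{1/2}$ on $E^s$ satisfies $|\lambda|\le e^{-\delta\pi/4}$. Moreover $A_1=A_{1/2}Q$, where $Q(E^u)=E^s$ and $\|Q\|$ is bounded in terms of $T$. Computing in an eigenbasis of $A_{1/2}$ gives ${\rm tr}\,A_1=\lambda\,{\rm tr}\,Q$. So if $\pi_0$ is large, $|\det A_s|<1$ for $s\ge1/2$, and $A_1$ has spectral radius less than $1$.

Stop the path at a parameter $s_*$ where the spectral radius is less than $1$, close to the infimum of such parameters. For $s\le s_*$, the eigenvalues of $A_s$ are then real with distinct moduli, and the smaller modulus is less than $1$. Let $E_s$ be the corresponding eigenline.

\smallskip
\emph{Keeping the connection.} Let $B_s(t)$ be the generators given by (P3). Add to $Z$ the field $B_{s(|v|)}(t)v$. Here $s(r)=0$ for $r\ge r_0$, $s(r)=s_*$ near $0$, and $|rs'(r)|\le\zeta$, with $r_0$ and $\zeta$ small. The size of this perturbation is as in (P3), and $\gamma$ becomes a sink. If $S$ is a point of $\gamma$, this is already a contradiction.

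Otherwise, consider a section centered at $p$. For $|u|=O(r_0)$, the new return map is
$$P'(u)=A_{s(|u|)}u+o(|u|)\qquad\text{as }r_0,\zeta\to0.$$
Let $u_0$ be a point of the section on the orbit from $S$ to $\gamma$. Choose $|u_0|$ comparable to $r_0$, and such that the orbit before $u_0$ avoids the perturbation. The direction of $u_0$ is close to $E_0$. Let $u_{j+1}$ be the orthogonal projection of $P'(u_j)$ on $E_{s(|u_j|)}$. By induction, $|u_{j+1}-P'(u_j)|=o(|u_j|)$, and the ratios $|u_{j+1}|/|u_j|$ stay in a compact subinterval of $(0,1)$. When $u_j$ is deep in the region $s=s_*$, choose $u_{j+1}$ instead on the strong stable manifold of the sink, which is tangent to $E_{s_*}$, and stop.

For a small fixed $\kappa$, the balls $B(P'(u_j),\kappa|u_j|)$ are disjoint, and they avoid $\gamma$ and the other crossings of this broken orbit. Just after the section the generators vanish, so we can realize the jumps there by small pushes (P1). Then $S$ reaches the basin of a sink, a contradiction.
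\end{proof}

We also need Katok's closing lemma \cite{Kat80}. Since our measures may have singularities in their supports, we recall why it applies.

\begin{Lemma}\label{Lem:katok}
Let $Y$ be smooth. Suppose that $A(Y)$ supports an aperiodic ergodic measure with $\lambda_1+\lambda_2\le0$ and $\lambda_2\ne0$. For any $\delta>0$, $A(Y)$ contains a periodic saddle or sink $\gamma$ with $\dv(\gamma)<\delta$.
\end{Lemma}

\begin{proof}
Both exponents are non-zero, and $\lambda_1<0$. The return map $P$ of Section~\ref{Sub:return} has Pesin charts whose sizes vary at an arbitrarily small exponential rate. Take a typical point $y$ in a compact Pesin block, and a return $y_m$ to the block very close to $y$. Put $x_k=y_k$ for $k<0$ and $x_k=y_{k\bmod m}$ for $k\ge0$. This pseudo-orbit has errors only at multiples of $m$.

The contraction principle in the charts gives an orbit $(q_k)$ of $P$ with
$$|q_k-x_k|\le C|y_m-y|\,e^{-\chi\dist(k,m\NN)},$$
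where $\chi>0$ is much larger than the rate of variation of the charts. The periodic pseudo-orbit gives in the same way a hyperbolic periodic orbit $\gamma$ with a negative exponent, and $q_k$ converges to $\gamma$ as $k\to+\infty$. The $\alpha$-limit set of $q_0$ meets the support of the measure, so $\gamma\subset A(Y)$.

By the exponential estimate, the logarithms of the Jacobians of $P^m$ at $\gamma$ and at $y$ differ by a bounded amount. So $\dv(\gamma)$ tends to $\lambda_1+\lambda_2$ as $y_m\to y$.
\end{proof}

\begin{Proposition}\label{Pro:regular}
Assume $(\star)$. If $\Lambda$ contains no singularity of negative divergence, then $\Lambda$ is dominated.
\end{Proposition}

\begin{proof}
Let $\delta,T$ be given by Proposition~\ref{Pro:saddle}. Take smooth Kupka-Smale fields $Y_k\to X$, and measures $\nu_k$ on $A(Y_k)$ as in Lemma~\ref{Lem:volume}. For large $k$, $\nu_k$ is not carried by a singularity, since a limit of such singularities would lie in $\Lambda$ and have negative divergence. If $\nu_k$ is aperiodic, then $\lambda_2\ne0$ by Proposition~\ref{Pro:capture}, and Lemma~\ref{Lem:katok} applies.

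In all cases $A(Y_k)$ contains a periodic orbit $\gamma_k$, which is not a source, with $\dv(\gamma_k)<\delta/2$. It is not a sink either, by Lemma~\ref{Lem:connect} and the freeness of $S$. We may assume that $\gamma_k$ converges to a set $\Gamma\subset\Lambda$.

If $\Gamma$ contains a singularity, then $\Gamma=\Lambda$ by Lemma~\ref{Lem:limit}. The periods tend to infinity, so the $\gamma_k$ are $T$-dominated, and so is $\Lambda$.

Assume that $\Gamma$ contains no singularity. If the periods are bounded along a subsequence, $\Gamma$ is a periodic orbit. Otherwise $\Gamma$ is $T$-dominated, hence hyperbolic by Lemma~\ref{Lem:generic}. In both cases $\Gamma$ is hyperbolic and supports a measure of mean divergence at most $\delta/2$. The shadowing lemma gives a periodic orbit $\gamma$ of $X$ attainable from $\Gamma$, with $\dv(\gamma)<\delta$. Thus $\gamma\subset\Lambda$.

The orbit $\gamma$ is a saddle, because $\Lambda$ is a quasi-attractor and $S$ is free. So $\Lambda$ contains $W^u(\gamma)$ and is the non-trivial homoclinic class of $\gamma$. It is therefore the Hausdorff limit of saddles homoclinically related to $\gamma$, whose periods tend to infinity and which spend most of their time near $\gamma$. Their mean divergence is less than $\delta$. They are $T$-dominated by Proposition~\ref{Pro:saddle}, and so is $\Lambda$.
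\end{proof}

\section{Dissipative singularities}\label{Sec:sing}

\subsection{The return map near a homoclinic loop}

Let $\rho$ be a singularity of index $2$ of $X\in\cal G$, with a non-trivial class. Its separatrices accumulate on $W^s(\rho)\setminus\{\rho\}$. By Hayashi's connecting lemma \cite{Hay97,WeX00} and (P1), there are smooth fields $Y$ arbitrarily close to $X$ which have a homoclinic loop at $\rho$ and are linear near $\rho$:
$$\dot x=\lambda x,\qquad\dot u=Bu,\qquad(x,u)\in\RR\times\RR^2,\quad\lambda>0.$$
Let $-\alpha\lambda$ and $-\alpha'\lambda$ be the real parts of the eigenvalues of $B$, with $0<\alpha\le\alpha'$. Then $\alpha\ne1$, and the divergence at $\rho$ is negative exactly when $\alpha+\alpha'>1$.

After rescaling the coordinates, the loop leaves through the section $\{x=1\}$ and comes back at a point $(0,e)$. Take the entrance section $\{(x,e+\xi e')\}$, with coordinates $(x,\xi)$.

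When the eigenvalues are real, we may assume that $e$ is a weak eigenvector, and we take for $e'$ a strong eigenvector. Indeed, a first push takes the loop off the strong stable manifold, so that it becomes tangent to the weak axis. A second push, very close to $\rho$, puts it on that axis. This push is $C^1$ small by the scale invariance of the linear field.

By (P2) we make the holonomy along the loop affine near $u=0$, without changing its derivative there, and we add a small translation $\mu$. For small $x>0$ the return map is then
\begin{equation}\label{e:return}
(x,\xi)\mapsto(\bar x,\bar\xi)=(\mu+a(u),\,b(u)),\qquad u=M(x)(e+\xi e').
\end{equation}
Here $a,b$ are independent linear forms, and $M(x)=\exp(\lambda^{-1}\log(1/x)B)$ has norm $O(x^\alpha)$. The separatrix first meets the entrance section at $(\mu,0)$.

\begin{Lemma}\label{Lem:trap}
Assume either that $\alpha>1$, or that the eigenvalues are real, $\alpha+\alpha'>1$ and $a(e)=0$. Then for small $\mu>0$ the separatrix is not contained in the chain recurrent class of $\rho$.
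\end{Lemma}

\begin{proof}
Consider the rectangle $\mu/2\le x\le2\mu$, $|\xi|\le K\mu^\alpha$. If $K$ is large, then $|\bar\xi|<K\mu^\alpha$ on it. In the first case $\bar x-\mu=O(\mu^\alpha)$. In the second case $\bar x-\mu=a(e')\xi x^{\alpha'}=O(\mu^{\alpha+\alpha'})$. In both cases $\bar x-\mu=o(\mu)$, so the rectangle is mapped into its interior. It contains $(\mu,0)$, and $\rho$ is not attainable from it.
\end{proof}

By Lemma~\ref{Lem:generic}, we conclude that $\alpha<1$. The next lemma is the classical construction of saddles near a loop, as in \cite{Shi65}.

\begin{Lemma}\label{Lem:horseshoe}
Let $x_j\to0$ satisfy $|a(M'(x_j)e)|\ge\kappa x_j^{\alpha-1}$ for some $\kappa>0$. There are $K,\kappa'>0$ such that, if $j$ is large and $|\mu+a(M(x_j)e)-x_j|\le\kappa'x_j$, then the map (\ref{e:return}) has a saddle fixed point in
$$R_j=\{|x-x_j|\le\kappa'x_j,\ |\xi|\le Kx_j^\alpha\}.$$
Its local stable manifold is a graph over $|\xi|\le Kx_j^\alpha$ inside $R_j$, which depends continuously on $\mu$. Its unstable manifold crosses $W^s(\rho)$ transversally. As $j\to\infty$, the period of the corresponding orbit tends to infinity, and its mean divergence tends to the divergence at $\rho$.
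\end{Lemma}

\begin{proof}
Take $K$ large and $\kappa'$ small. On $R_j$ we have $|\bar\xi|<Kx_j^\alpha$ and
$$|\partial_x\bar x|\ge\tfrac\kappa2x_j^{\alpha-1},\qquad\partial_x\bar\xi=O(x_j^{\alpha-1}),\qquad\partial_\xi\bar x,\ \partial_\xi\bar\xi=O(x_j^\alpha).$$
On the line $x=x_j$ we have $\bar x=O(x_j+x_j^{2\alpha})=o(x_j^\alpha)$. So on the sides $x=(1\pm\kappa')x_j$ the values of $\bar x$ have opposite signs and are of order $x_j^\alpha\gg x_j$. Hence $R_j$ is stretched across itself and across $\{x=0\}$.

The estimates give an invariant expanded cone $|d\xi|\le K'|dx|$, and a strong contraction transverse to it. The graph transform gives the saddle and its invariant manifolds. Its orbit spends a bounded time outside the linear neighborhood, which gives the last claim.
\end{proof}

If the eigenvalues are not real, then $a(M(x)e)=Cx^\alpha\cos(\omega\log x+\varphi)$ with $C,\omega\ne0$. The lemma then applies to the zeros $x_j$ of this function. If the eigenvalues are real and $a(e)\ne0$, it applies to any sequence $x_j\to0$.

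\subsection{Domination}

\begin{Proposition}\label{Pro:singular}
Let $X\in\cal G$, and let $\sigma$ be a singularity of index $2$ whose class $\Lambda$ is non-trivial. If $\Lambda$ contains a singularity $\rho$ of negative divergence, then $\Lambda$ is dominated.
\end{Proposition}

\begin{proof}
If $\rho$ has index $2$, we may take $\sigma=\rho$. Let $S=W^u(\sigma)$, so that $(\star)$ holds. There are three cases.

\smallskip
\emph{Case 1: $\rho$ has index $2$ and real eigenvalues.} Consider a loop as above. Along it, let $E\subset\cal N$ be the line bundle tangent to $W^s(\rho)$. Let $F\subset\cal N$ be the invariant line bundle which, on the outgoing part of the loop, is tangent to the plane spanned by the $x$-axis and the weak axis. Then $a(e)=0$ exactly when $E=F$.

Take $T$ as in the proof of Proposition~\ref{Pro:saddle}, with $\eps$ so small that the perturbations stay in the neighborhood given by Item 2 of Lemma~\ref{Lem:generic}. Suppose that $\|\psi_T|_E\|>\frac12\|\psi_T|_F\|$ at some point of the loop. By Lemma~\ref{Lem:exchange} and (P3), a perturbation along a segment of length $T$ keeps the loop and sends $F$ to $E$. In a smaller linear neighborhood of $\rho$ we then have $a(e)=0$, and Lemma~\ref{Lem:trap} contradicts Item 2.

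So all these loops are $T$-dominated. As $Y\to X$, any Hausdorff limit of the loops contains a separatrix of $\rho$, hence contains $\Lambda$. Thus $\Lambda$ is $T$-dominated.

\smallskip
\emph{Case 2: $\rho$ has index $2$ and non-real eigenvalues.} Take the zeros $x_j$. Lemma~\ref{Lem:horseshoe} applies for all $\mu$ with $|\mu-x_j|\le\kappa'x_j$. The stable graph meets $\{\xi=0\}$ at a point $x(\mu)$ of the same interval, so $x(\mu)=\mu$ for some $\mu$. For this parameter, $S$ reaches the stable manifold of the saddle.

For large $j$ this saddle has a long period and negative mean divergence, so it is $T$-dominated by Proposition~\ref{Pro:saddle}. Let $Y\to X$, with $j$ large for each $Y$. These saddles accumulate on $\rho$, and Lemma~\ref{Lem:limit} shows that $\Lambda$ is $T$-dominated.

\smallskip
\emph{Case 3: $\rho$ has index $1$.} Apply the construction above to $-X$. In the real case, make $a(e)\ne0$ by a small perturbation. Lemma~\ref{Lem:horseshoe}, with $\mu=x_j-a(M(x_j)e)$, gives fields $Y_k\to X$ with saddles $\gamma_k$ such that $W^u(\rho_{Y_k})$ meets $W^s(\gamma_k)$ transversally. These saddles accumulate on $\rho$, their periods tend to infinity, and $\dv(\gamma_k)<0$.

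All these properties are open, so we may take $Y_k$ Kupka-Smale. By Item 3 of Lemma~\ref{Lem:generic}, $\sigma_{Y_k}\dashv\rho_{Y_k}$, and hence $\gamma_k\subset A(Y_k)$. We conclude by Proposition~\ref{Pro:saddle} and Lemma~\ref{Lem:limit}.
\end{proof}

\section{Quasi-attractors: Proof of Theorems~\ref{Thm:A} and~\ref{Thm:B}}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:A}]
Let $X\in\cal G$, and let $C(\sigma)$ be a non-trivial class of a singularity. Replacing $X$ by $-X$ if necessary, we assume that $\sigma$ has index $2$. Then $(\star)$ holds for $S=W^u(\sigma)$. By Propositions~\ref{Pro:regular} and~\ref{Pro:singular}, $C(\sigma)$ is dominated. By Items 2 and 6 of Lemma~\ref{Lem:generic}, it is a singular hyperbolic attractor.

It remains to pass to an open set. By \cite[Theorems A and B]{CrY21}, for a dense open set of vector fields, every non-trivial singular hyperbolic Lyapunov stable class is a robustly transitive attractor and a homoclinic class. Take $X\in\cal G$ such that $X$ and $-X$ lie in this set. For $Y$ near $X$, the continuation of each of the above attractors and repellers is transitive and singular hyperbolic, and it is the class of the singularities it contains. A trivial class $\{\sigma\}$ remains trivial, by upper semi-continuity and the hyperbolicity of $\sigma$. There are finitely many singularities, so the conclusion holds on a neighborhood of $X$.
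\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:B}]
Let $X\in\cal G$ and $z\in\cal D$. Assume that $z$ is not in the basin of a periodic sink. Then $(\star)$ holds for $S=\{z\}$ and $\Lambda=\omega(z)$.

If $\Lambda$ contains no singularity, it is dominated by Proposition~\ref{Pro:regular}, hence hyperbolic by Lemma~\ref{Lem:generic}. A hyperbolic quasi-attractor is an attractor.

If $\Lambda$ contains a singularity, then either it is a singular sink, or it is an isolated singular hyperbolic class by the previous proof. In the latter case it is an attractor, because it is a quasi-attractor.

So the union of the basins, which is open, contains $\cal D$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{Cor:C}]
Let $O$ be a non-empty open subset of the surface. The diffeomorphisms for which $O$ meets the basin of a hyperbolic attractor form an open set. To see that this set is dense, suspend a smooth diffeomorphism $f$ and apply Theorem~\ref{Thm:B} to a nearby vector field. This field has no singularity, and its return map is $C^1$ close to $f$. Let $O$ range over a countable basis.
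\end{proof}

\end{document}
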